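\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\fa{\mathfrak a}\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}\newcommand\ff{\mathfrak f}
\newcommand\fg{\mathfrak g}\newcommand\fh{\mathfrak h}
\newcommand\fm{\mathfrak m}\newcommand\fs{\mathfrak s}
\newcommand\ft{\mathfrak t}
\newcommand\JJ{\mathcal J}\newcommand\KK{\mathcal K}\newcommand\VV{\mathcal V}
\newcommand\Z{\mathbb Z}\newcommand\SO{\mathit{SO}}
\newcommand\der{\mathrm{der}}\newcommand\scn{\mathrm{sc}}
\DeclareMathOperator\ord{ord}\DeclareMathOperator\rk{rk}
\DeclareMathOperator\Ad{Ad}\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tr{tr}\DeclareMathOperator\vol{vol}
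\DeclareMathOperator\sgn{sgn}\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Gal{Gal}\DeclareMathOperator\Hom{Hom}

\title[Stability without the exponential map]
{Stability of supercuspidal character sums without the exponential map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the character sums attached to Kaletha's regular and
non-singular supercuspidal L-packets are stable, and agree across inner
forms, over non-Archimedean local fields of any characteristic and any
absolute ramification. The group is tame, and the conditions on the residual
characteristic depend only on its root datum. We also show that the regular
packets are minimal among sets supporting a stable character.
\end{abstract}
\maketitle

\section{Introduction}

In \cite[Theorem 5.8]{DS}, DeBacker and Spice show that Reeder's unramified,
toral supercuspidal L-packets \cite{Ree} have stable character sums, once the
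inducing data are twisted by a quadratic character. Kaletha
\cite[\S6]{Kal19} allows ramified tori, and Fintzen, Kaletha, and Spice
\cite[\S4.4]{FKS} treat all the regular and non-singular packets of
\cite{Kal19,KalSLP}. These theorems assume that the ground field \(F\) has
characteristic \(0\), and that its residual characteristic \(p\) is large
enough for the exponential map to converge on all topologically nilpotent
elements. In the form of \cite[Restriction 12.4.1]{DR}, the condition is
\(p\ge(2+e_F)n\), where \(e_F\) is the ramification degree of
\(F/\mathbb Q_p\) and \(n\) is the dimension of a faithful representation of
the group. However large \(p\) may be, this excludes every sufficiently
ramified \(p\)-adic field and every function field.

In this paper, we remove the restriction. We ask only that the group be tame,
and that \(p\) be odd, good, and prime to the torsion of the root datum
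(Hypothesis \ref{hyp:p}). This covers the setting of \cite{KalSLP} and, by
Remark \ref{rem:z}, that of \cite[\S5]{Kal19}. A packet is described by an
elliptic torus \(S\) and a character \(\theta\) of \(S(F)\). Its members on an
inner form \(G_1\) are the constituents of representations \(\pi_j\), indexed
by the rational classes of admissible embeddings \(j\colon S\to G_1\). Our
main result, Theorem \ref{thm:stable}, says that the distributions
\[
e(G_1)\sum_j\Theta_{\pi_j},
\]
where \(e(G_1)\) is the Kottwitz sign, are stable and are transfers of one
another. In particular, they take equal values at any two stably conjugate,
strongly regular elements, which need not be elliptic or tame. Stability also
holds for the analogous distributions attached to singular \(\theta\). For
regular \(\theta\), the members of a packet occur with equal coefficients in
any stable virtual character (Corollary \ref{cor:minimal}). We do not address
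the character identities for non-trivial endoscopic groups.

Some cases have been reached by other means. In depth zero, Kazhdan and
Varshavsky \cite{KV06} replace the logarithm by a quasi-logarithm, as we do,
and Bezrukavnikov and Varshavsky \cite{BV} work in positive characteristic
using affine Springer fibres. Fu \cite{Fu25} finds, in each non-empty elliptic
Fargues--Scholze packet, a combination of characters that is stable on the
elliptic set, and everywhere in characteristic \(0\); see also \cite{KV25}.
This overlaps with our theorem when the Fargues--Scholze parametrisation is
known to agree with Kaletha's, as in the depth-zero setting of \cite{Fu26}.
Cotner and Feng \cite{CF} prove such agreement for maximally unramified tori
and for certain groups of type \(A\); in general, they prove it on a
finite-index subgroup of the Weil group. We do not use this geometric work.

After fixing notation in \S\ref{sec:notation}, we construct in
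\S\ref{sec:MP} a quasi-logarithm \(L\) that respects all Moy--Prasad
filtrations. In \S\ref{sec:families}, we introduce a property of systems of
measures, called goodness, that includes stability. It is preserved by
multiplication by stable functions, by inclusion of suitable subgroups, and
by the Fourier transform. The last fact is a theorem of Waldspurger
\cite{Wal} in characteristic \(0\). We prove it in positive characteristic
(Theorem \ref{thm:fourier}) by adapting his global argument, in the spirit of
\cite{KP} and \cite[Appendix B]{KV06}.

The main computation is in \S\ref{sec:char}. In positive characteristic,
\(\theta\) can have order \(p^2\) on the pro-\(p\) part of \(S(F)\), and then
it is not linear in any coordinates. So we do not try to express characters
by Fourier transforms of individual orbital integrals. We work with the
character of the inducing representation, and use three ingredients.
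\begin{itemize}
\item A descent along the topological Jordan decomposition
(Proposition \ref{prop:descent}), modelled on \cite{DR,KV06}.
\item The stable invariance of the sign that arises in this descent
(Proposition \ref{prop:sign}). This rests on the twisting character of
\cite{FKS}, and is a small part of the sign computations of
\cite{DS,Kal19,FKS}.
\item An exact formula for one step of Yu's construction on the topologically
unipotent set (Proposition \ref{prop:step}). After applying \(L\) and the
Fourier transform, the step becomes the inclusion of a Lie subalgebra.
\end{itemize}
The third ingredient is the main new one. It is inspired by the asymptotic
expansions of Kim--Murnaghan \cite{KM} and Spice \cite{Spi}, but needs neither
homogeneity results nor the approximations and Gauss sums of \cite{AS}.
In \S\ref{sec:stable}, we combine these results to prove stability.

\section{Notation}\label{sec:notation}

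\subsection{Fields and groups}

\begin{defn}
Let \(F\) be a non-Archimedean local field, with valuation \(\ord\) normalised
by \(\ord F^\times=\Z\), and with residue field \(\ff\) of cardinality \(q\)
and characteristic \(p\). Put \(\Gamma=\Gal(F^{\mathrm{sep}}/F)\). Fix a
character \(\psi\) of \(F\) that is trivial on the maximal ideal, but not on
the ring of integers.

For a connected, reductive \(F\)-group \(H\), write \(\fh\) for its Lie
algebra (or the rational points thereof), \(H_\scn\) for the simply connected
cover of \(H_\der\), and \(\rk H\) for its \(F\)-rank. The Kottwitz sign
\cite{Kot} is \(e(H)=(-1)^{\rk H^*-\rk H}\), where \(H^*\) is the quasi-split
inner form. An element of \(H\) or \(\fh\) is \emph{regular} if its
centraliser is a maximal torus.
\end{defn}

Throughout, \(G\) is a connected, reductive \(F\)-group, with absolute root
datum \((X^*,\Phi,X_*,\Phi^\vee)\) and Weyl group \(W\), that satisfies the
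following.

\begin{hyp}\label{hyp:p}
The group \(G\) splits over a tame extension. The prime \(p\) is odd and good
for \(\Phi\), and neither \(X^*/\Z\Phi\) nor \(X_*/\Z\Phi^\vee\) has
\(p\)-torsion.
\end{hyp}

\begin{rem}\label{rem:p}
The conditions on an odd prime \(p\) hold if \(p\nmid|W|\), or if
\(G=\mathrm{GL}_n\). They imply the same absence of torsion for every subset
of \(\Phi\) \cite[\S2]{Her}. So Hypothesis \ref{hyp:p} passes to connected,
reductive subgroups containing a tame maximal torus, to their inner forms, and
to finite extensions of \(F\). It also implies that centralisers of semisimple
elements of \(\fg\) are connected \cite{Ste}.
\end{rem}

\subsection{Tori and their embeddings}

Fix a tame, elliptic, maximal torus \(S\) in \(G\).

\begin{defn}
A \emph{standard subgroup} is a connected, reductive \(F\)-subgroup \(H\) of
\(G\) containing \(S\). Its root system \(\Phi(H)\) is closed in \(\Phi\), so
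\(\fh\) is the space of \(Z(H)\)-fixed vectors in \(\fg\). An \emph{inner
form} of \(H\) is an \(F\)-group \(H_1\), together with a \(\Gamma\)-stable
\(H(F^{\mathrm{sep}})\)-orbit \(\Xi\) of isomorphisms \(H\to H_1\) over
\(F^{\mathrm{sep}}\).

If \(M\subseteq H\) is standard, then \(\Xi/M\) is an \(F\)-variety that is
homogeneous under \(H_1\). A point \(\xi\in(\Xi/M)(F)\) determines a subgroup
\(M_\xi\) of \(H_1\), which is an inner form of \(M\). The elements of
\(\JJ(H_1)=(\Xi/S)(F)\) are the \emph{admissible embeddings}
\(j\colon S\to H_1\). The fibre of \(\JJ(H_1)\to(\Xi/M)(F)\) over \(\xi\) is
\(\JJ(M_\xi)\). For \(j\) in this fibre, we also write \(M_j\) for \(M_\xi\).
\end{defn}

\begin{rem}\label{rem:homog}
Let \(k\) be a non-Archimedean local field or a global function field. Simply
connected, semisimple \(k\)-groups have trivial \(H^1\) \cite{BT,Har}.
Consider a homogeneous space under such a group whose geometric stabilisers
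are maximal tori. They define a \(k\)-torus \(T\). The space has a rational
point if and only if its obstruction class in \(H^2(k,T)\) vanishes, and then
its rational orbits form a torsor under \(H^1(k,T)\). If \(k\) is local and
\(T\) is anisotropic, then \(H^2(k,T)=0\). Thus \(\JJ(H_1)\) consists of
exactly \(|H^1(F,S_\scn)|\) orbits under \(H_{1,\scn}(F)\), where \(S_\scn\)
is the preimage of \(S\) in \(H_\scn\).
\end{rem}

\begin{defn}
For \(j\in\JJ(H_1)\), let \(x_j\) be the point of the reduced building of
\(H_1\) determined by \(jS\), and \(\KK_j\) its stabiliser in \(H_1(F)\). This
group is compact modulo the centre. For a measure \(m\) on \(H_1(F)\) or
\(\fh_1\), let \(\overline m\) be its average under conjugation by \(\KK_j\).
Write \(m\sim m'\) if \(\overline m=\overline{m'}\).
\end{defn}

\begin{defn}
Let \(A\) be the maximal split subtorus of \(S\), which is central in \(G\).
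Fix a uniformiser \(\varpi\), and put
\(\Lambda=\{\lambda(\varpi):\lambda\in X_*(A)\}\). Let \(S_{p'}\) be the group
of elements of \(S(F)\) whose order modulo \(\Lambda\) is finite and prime to
\(p\).
\end{defn}

The Kottwitz homomorphism identifies \(S(F)/S(F)_0\) with the Frobenius
invariants in the inertial coinvariants of \(X_*(S)\). Since \(S\) is tame,
tensoring with \(\Z_{(p)}\) turns this group into \(X_*(A)\otimes\Z_{(p)}\).
So \(S(F)/\Lambda S(F)_{0+}\) is finite of order prime to \(p\), and
\(S(F)=S_{p'}\times S(F)_{0+}\).

\section{Moy--Prasad filtrations}\label{sec:MP}

For a point \(y\) of the building, write \(G_{y,t}\subseteq G(F)\) and
\(\fg_{y,t}\) for the Moy--Prasad filtrations, and \(\mathsf G_y\) for the
reductive quotient of the parahoric. Put \(G_{0+}=\bigcup_yG_{y,0+}\) and
\(\fg_{0+}=\bigcup_y\fg_{y,0+}\). These sets are open and closed, and
\(\fg_{y,0}\cap\fg_{0+}\) is the preimage of the nilpotent cone of
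\(\mathsf G_y\) \cite{AD02}. By Hypothesis \ref{hyp:p}, the target of the
Kottwitz homomorphism has no \(p\)-torsion. So every topologically unipotent
element lies in a parahoric subgroup, and \(G_{0+}\) is the set of all such
elements. For a tame twisted Levi subgroup \(M\), the groups
\((M,G)_{y,(t,t')}\) are as in \cite[\S2]{Yu}.

\subsection{A bilinear form and a quasi-logarithm}

The next construction is a variant of those in \cite[\S9.3]{BR} and
\cite[\S1.8]{KV06}.

\begin{prop}\label{prop:BL}
There are an invariant, symmetric bilinear form \(B\) on \(\fg\), and a
conjugation-equivariant morphism \(L\colon G\to\fg\) with \(L(1)=0\) and
\(dL_1=\mathrm{id}\), both defined over \(F\), with the following property.
Over a tame splitting field, both extend to a Chevalley model over the ring of
integers, and \(B\) is perfect there.
\end{prop}

\begin{proof}
Equivariant objects are carried along by inner twists, and all Chevalley
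models are conjugate under the adjoint group. So we may assume that \(G\) is
quasi-split, and fix a tame, Galois splitting field \(E\) and a Galois-stable
model with maximal torus \(T\). By tameness, there is an integer \(a\) of
\(E\) with trace \(1\). By \emph{averaging} we mean the projection
\(v\mapsto\sum_{\sigma\in\Gal(E/F)}\sigma(av)\) onto Galois invariants.

For a representation \(\rho\) of the Chevalley group, the formula
\(Y\mapsto\tr((\rho(g)-1)d\rho(Y))\) defines an equivariant map
\(G\to\fg^*\). Its derivative at \(1\) is an invariant, symmetric form. On
\(\ft\), this form is \(\sum d\mu\otimes d\mu\), the sum running over the
weights of \(\rho\). Using virtual representations, we may replace the weights
by any finite, \(W\)-stable subset of \(X^*\). For an exceptional component of
\(\Phi\), take its roots. For a classical component, take the orbit of a lift
to \(X^*\) of \(|\pi_1(G_\der)|\) times the highest weight of the standard
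representation. For a long root \(\alpha\) of the component,
\(\sum\langle\mu,\alpha^\vee\rangle^2\) is four times the dual Coxeter number
in the first case, and \(2\) or \(4\) times \(|\pi_1(G_\der)|^2\) in the
second. It is thus prime to \(p\), and it vanishes for roots of the other
components. Taking a linear combination and averaging, we get an integral map
\(L_1\colon G\to\fg^*\) over \(F\) whose derivative \(B_1\) satisfies
\(B_1(H_\alpha,H_\alpha)=2\) for all long \(\alpha\). Here
\(H_\alpha=d\alpha^\vee(1)\).

Put \(b_\alpha=\frac12B_1(H_\alpha,H_\alpha)\), which is a unit for every
root. By invariance, \(B_1\) pairs opposite Chevalley root vectors to
\(\pm b_\alpha\), and \(B_1(H_\alpha,\cdot)=b_\alpha\,d\alpha\) on \(\ft\).
Put \(D=G/G_\der\). We look for \(B\) of the form \(B_1+\beta\), with
\(\beta\) an integral form on \(\Lie D\). In the reduction \(\bar\ft\), let
\(Z\) be the common kernel of the \(d\alpha\), and \(Q\) the span of the
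\(H_\alpha\). The simple \(d\alpha\) are linearly independent on \(\bar\ft\).
So \(B\) is perfect as soon as it induces a non-degenerate form on
\(Z/(Z\cap Q)\). This space embeds in the reduction \(\bar\ft/Q\) of
\(\Lie D\). Hence, by lifting and averaging, we can make \(B\) induce any
Galois-invariant, symmetric form on it.

Now \(Z\) is the reduction of \(X_*(Z(G)^\circ)\). The space \(Z\cap Q\) has a
basis that \(\Gamma\) permutes up to sign, with one vector for each component
of type \(A_{n-1}\) with \(p\mid n\). Both spaces are therefore self-dual as
representations of the inertia group of \(E/F\). That group is cyclic of order
prime to \(p\), so the quotient is self-dual too. Pairing eigenspaces for
inverse characters, and using Hilbert's Theorem 90, gives a non-degenerate,
Galois-invariant form. This produces \(B\).

Finally, average the map \((t_i)\mapsto(t_i-1)\) to get
\(L_D\colon D\to\Lie D\), and define \(L\) by
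\(B(L(g),\cdot)=L_1(g)+\beta(L_D(g),\cdot)\).
\end{proof}

Fix \(B\) and \(L\). They restrict to every standard subgroup and pass to its
inner forms, with the same properties. So the rest of this section applies to
all those groups. The annihilator of \(\fg_{y,t}\) under \(\psi\circ B\) is
\(\fg_{y,(-t)+}\). If \(y\) is in the building of a tame twisted Levi subgroup
\(M\), then \(\fg_{y,t}=\fm_{y,t}\oplus\fm^\perp_{y,t}\).

\begin{defn}
Give each non-degenerate subspace of \(\fg\) its self-dual measure. This
determines Haar measures on reductive subgroups of maximal rank, and invariant
measures on the rational points of the corresponding homogeneous spaces. We
identify a locally constant function with the measure of which it is the
density. The Fourier transform of a compactly supported measure \(m\) on
\(\fg\) is \(\hat m(Z)=\int\psi(B(Y,Z))\,dm(Y)\). If \(C\) is a coset of a
compact group, then \([C]\) is the invariant probability measure on \(C\).
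\end{defn}

\begin{lem}\label{lem:L}
Let \(y\) be a point of the building of \(G\).
\begin{enumerate}
\item For \(t>0\), the map \(L\) is a measure-preserving bijection
\(G_{y,t}\to\fg_{y,t}\) that induces the Moy--Prasad isomorphism modulo depth
\(2t\). If also \(t'>0\), then
\(L(gg')\in L(g)+L(g')+\fg_{y,t+t'}\) for \(g\in G_{y,t}\) and
\(g'\in G_{y,t'}\).
\item If \(y\) is in the building of a tame twisted Levi subgroup \(M\), then,
for \(r>0\) and \(g\in M_{y,0+}\),
\[
L\bigl(g\,(M,G)_{y,(r+,(r/2)+)}\bigr)=L(g)+\fm_{y,r+}+\fm^\perp_{y,(r/2)+}.
\]
\item The map \(L\) is a homeomorphism \(G_{0+}\to\fg_{0+}\) that preserves
centralisers. If \(u\in G_{0+}\) and \(\xi\colon G\to G_1\) is an inner twist,
then \(\xi(u)\) is rational if and only if \(\xi(L(u))\) is, and in that case
\(\xi(u)\in G_{1,0+}\).
\item The map \(L\) induces an equivariant \(\ff\)-isomorphism from the
unipotent variety of \(\mathsf G_y\) to its nilpotent cone.
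\end{enumerate}
\end{lem}

\begin{proof}
Choose a maximal torus \(T\), contained in \(M\) in case (2), whose apartment
over a tame splitting field \(E\) contains \(y\). Use root coordinates
\(a_\alpha\) and toral coordinates \(1+b_i\) on the big cell of a Chevalley
model, and the corresponding linear coordinates on \(\fg\). Assign depth
\(\ord a_\alpha+\alpha(y)\) to \(a_\alpha\), and depth \(\ord b_i\) to
\(b_i\). Both \(G(E)_{y,t}\) and \(\fg(E)_{y,t}\) are defined by requiring all
coordinates to have depth at least \(t\).

Each coordinate of \(L(gg')\) is an integral power series in the coordinates
of \(g\) and \(g'\). By \(T\)-equivariance, a coordinate of weight \(\alpha\)
involves only monomials of weight \(\alpha\). So the depth of a term is at
least the sum of the depths of its factors. The linear part of \(L\) is the
identity, and every monomial in \(L(gg')-L(g)-L(g')\) involves both \(g\) and
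\(g'\). This gives the congruences in (1). Bijectivity follows over \(E\) by
successive approximation, and over \(F\) by taking Galois invariants. Since
\(L\) carries cosets of filtration subgroups to cosets of filtration lattices,
it preserves measure.

For (2), take \(g'\in(M,G)_{y,(r+,(r/2)+)}\). A root outside \(M\) is
non-trivial on \(Z(M)^\circ\). So a monomial in an \(\fm\)-coordinate of
\(L(gg')-L(g)\) contains either an \(M\)-coordinate of \(g'\) or two other
coordinates of \(g'\), and has depth greater than \(r\). The remaining
coordinates have depth greater than \(r/2\). This gives one inclusion between
two compact, open sets of equal measure.

For (3), suppose that \(u\in G_{y_0,0+}\) and \(L(u)\in\fg_{y_1,0+}\). By
convexity, \(L(u)\in\fg_{y,0+}\) for all \(y\in[y_0,y_1]\). The set of such
\(y\) with \(u\in G_{y,0+}\) is open. It is also closed: if \(y'\) belongs to
it and is close to \(y\), then \(G_{y,0+}\subseteq G_{y',0+}\), and \(L\) is
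injective on the larger group. Thus \(u\in G_{y_1,0+}\), and (1) shows that
\(L\) is injective on \(G_{0+}\). This holds over every finite extension of
\(F\), so (3) follows by equivariance.

For (4), move \(y\) in its facet so that it becomes hyperspecial over a finite
extension. Integrality of \(L\) gives \(L(g)\in\fg_{y,0}\) and
\(L(gG_{y,0+})\subseteq L(g)+\fg_{y,0+}\) for \(g\in G_{y,0}\), also over
unramified extensions. So \(L\) induces an equivariant morphism
\(\mathsf G_y\to\Lie\mathsf G_y\) that sends \(1\) to \(0\), with derivative
the identity. Any such morphism restricts to an isomorphism of the unipotent
variety with the nilpotent cone (\cite[\S9.3]{BR}, \cite[\S1.8]{KV06}).
\end{proof}

\subsection{Averages of cosets}

\begin{lem}\label{lem:hensel}
Let \(y\) be in the building of a tame twisted Levi subgroup \(M\), and let
\(r\ge0\). Suppose that \(Z\in\fm_{y,-r}\), and that \(\ad Z\) maps
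\(\fm^\perp_{y,t}\) onto \(\fm^\perp_{y,t-r}\) for all \(t\). The following
pairs of measures have the same average under \(G_{y,0+}\):
\begin{enumerate}
\item \([Z+\fm_{y,0}+\fm^\perp_{y,-r/2}]\) and \([Z+\fm_{y,0}]\), if \(r>0\);
\item \([Z+\fg_{y,0+}]\) and \([Z+\fm_{y,0+}]\), if \(r=0\).
\end{enumerate}
\end{lem}

\begin{proof}
Put \(\fb=\fm_{y,0}\) in the first case, and \(\fb=\fm_{y,0+}\) in the second.
For positive \(t\ge r/2\), put \(\fa_t=\fb+\fm^\perp_{y,t-r}\). Let
\(Y\in\fm^\perp_{y,t}\) and \(g=L^{-1}(Y)\). Then \(\Ad g\) preserves
\(\fa_{t+}\), and \(\Ad(g)Z-Z-[Y,Z]\) lies in
\(\fg_{y,2t-r}\subseteq\fa_{t+}\). The elements \([Y,Z]\) represent all of
\(\fa_t/\fa_{t+}\). So every coset of \(\fa_{t+}\) in \(Z+\fa_t\) is conjugate
to \(Z+\fa_{t+}\), and \([Z+\fa_t]\) and \([Z+\fa_{t+}]\) have the same
average. Now let \(t\) tend to infinity.
\end{proof}

\section{Stable families}\label{sec:families}

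In this section, \(H\) is a standard subgroup.

\subsection{Good systems of measures}

Let \(\VV\) be \(H\) or \(\fh\), and let \(\fc=\fc_H\) be its
invariant-theoretic quotient by \(H\). For each inner form \(H_1\), write
\(\VV_1\) for \(H_1\) or \(\fh_1\), and \(\chi\colon\VV_1\to\fc\) for the
natural map. For regular \(c\in\fc(F)\), the stable orbital integral
\(\SO_c(h)\) of \(h\in C_c^\infty(\VV_1(F))\) is the integral of \(h\) over
the rational points of the homogeneous space \(\chi^{-1}(c)\). It is locally
constant in \(c\).

\begin{defn}
A finite tuple of test functions \(h_i\) on inner forms \(\VV_i\), with
repetitions allowed, is \emph{null} if \(\sum_i\SO_c(h_i)=0\) for all regular
\(c\). By the Weyl integration formula, it is equivalent that the measure
\(\sum_i\chi_*h_i\) vanish. A family of distributions \(D^{H_1}\), one for
each inner form, is \emph{stable} if \(\sum_iD^{H_i}(h_i)=0\) for every null
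tuple. A \emph{stable function} is a family of locally constant functions
whose value at a regular element depends only on its image in \(\fc\).
\end{defn}

Thus the members of a stable family are stable distributions that are
transfers of one another. Characters of \((H/H_\der)(F)\) give stable
functions. By Lemma \ref{lem:L}(3), so do the characteristic functions of
\(H_{0+}\) and \(\fh_{0+}\).

\begin{defn}\label{defn:good}
A \emph{system} on \(\VV\) assigns to each inner form \(H_1\) and each
\(j\in\JJ(H_1)\) a compactly supported, complex measure \(m_j\) on
\(\VV_1(F)\), compatibly with isomorphisms of inner forms. It is
\emph{smooth} if the \(m_j\) have locally constant densities. It is
\emph{good} if
\begin{itemize}
\item[(a)] the measure \(\chi_*m_j\) is independent of \(H_1\) and \(j\); and
\item[(b)] for each test function \(h\), the function
\(j\mapsto\overline m_j(h)\) has compact support, and the distributions
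\(D^{H_1}=\int_{\JJ(H_1)}\overline m_j\,dj\) form a stable family.
\end{itemize}
\end{defn}

\begin{rem}\label{rem:ops}
Good systems form a vector space, and goodness depends only on the measures
\(\overline m_j\). Translation by a rational central element preserves null
tuples, hence good systems. The same holds for \(Y\mapsto-Y\) on \(\fh\) and,
for smooth systems, for multiplication by a stable function. By Lemma
\ref{lem:L}(1,3), the map \(L\) matches stable orbital integrals on
\(H_{0+}\) with those on \(\fh_{0+}\). So a smooth system \((m_j)\) supported
on \(H_{0+}\) is good if and only if \((L_*m_j)\) is.
\end{rem}

If \(M\subseteq H\) is standard and \((m_j)\) is a system on \(M\) or \(\fm\),
then the inclusions \(M_j\subseteq H_1\) turn it into a system
\((\iota m_j)\) on \(H\) or \(\fh\). The next lemma is a form of
Harish-Chandra descent.

\begin{lem}\label{lem:lift}
Suppose that \((m_j)\) is good, and that one of the following holds.
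\begin{enumerate}
\item It is a system on \(\fm\), supported where
\(\lvert\det(\ad Y\mid\fm^\perp)\rvert\) takes a fixed non-zero value.
\item It is a system on \(M=C_H(s)^\circ\) for some \(s\in S_{p'}\), supported
on \(sM_{0+}\).
\end{enumerate}
Then \((\iota m_j)\) is good.
\end{lem}

\begin{proof}
Condition (a) follows by pushing forward along \(\fc_M\to\fc_H\).

For \(\xi\in(\Xi/M)(F)\), let \(\Omega_\xi\) be the subset of \(\fm_\xi\) or
\(M_\xi(F)\) described in the hypothesis. Its characteristic function
\(1_\Omega\) is a stable function. We claim that the \(\xi\) for which
\(\Omega_\xi\) meets a given compact set lie in a compact set.

In case (1), consider the morphism
\((\xi,Y)\mapsto(Y,\chi(Y))\) from \(\{(\xi,Y):Y\in\fm_\xi\}\) to
\(\fh_1\times_{\fc_H}\fc_M\). Where the determinant is non-zero, both sides
are \'etale over \(\fh_1\). The morphism is bijective on geometric points
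there, because the centraliser of the semisimple part of \(Y\) is connected
and lies in \(M_\xi\). So it is an isomorphism there, and the claim follows
because \(\fc_M\to\fc_H\) is finite. In case (2), choose \(n\) prime to \(p\)
with \(\lambda=s^n\in\Lambda\). If \(\gamma=\xi(s)u\in\Omega_\xi\), then \(u\)
is the topologically unipotent \(n\)th root of \(\gamma^n\lambda^{-1}\). So
\(\xi(s)\) stays in a compact set when \(\gamma\) does. The claim follows
because \(\xi\mapsto\xi(s)\) is a finite morphism onto a closed conjugacy
class.

Now let \(h\) be a test function on \(\VV_1(F)\), and let \(h_\xi\) be its
restriction to \(\Omega_\xi\), extended by zero to \(\fm_\xi\) or
\(M_\xi(F)\). Choose a compact, open subgroup of \(H_1(F)\) that fixes \(h\).
By the claim, the \(\xi\) with \(h_\xi\ne0\) fall into finitely many orbits
under this subgroup, say with representatives \(\xi_l\) and volumes \(v_l\).
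So \(j\mapsto(\iota\overline m_j)(h)\) has compact support, and its integral
is
\[
\sum_lv_lD^{M_{\xi_l}}(h_{\xi_l}).
\]
Averaging further over the group \(\KK_j\) attached to \(H_1\) replaces this
function by its mean on each compact, open set \(\KK_j\cdot j\). This
preserves compactness of the support, and the integral.

Suppose that \(c'\in\fc_M(F)\) has regular image \(c\in\fc_H(F)\). The variety
of pairs \((\xi,Y)\), with \(Y\) in \(\fm_\xi\) or \(M_\xi\) lying over
\(c'\), maps isomorphically onto \(\chi^{-1}(c)\). Fubini's theorem gives
\[
\sum_lv_l\SO_{c'}(h_{\xi_l})=1_\Omega(c')\SO_c(h).
\]
Such \(c'\) are dense among the regular points of \(\fc_M(F)\). So replacing
each member \(h\) of a null tuple by the functions \(v_lh_{\xi_l}\) gives a
null tuple for \(M\). This proves (b).
\end{proof}

\subsection{Green functions}\label{sec:green}

Suppose in this subsection that \(S\) is \emph{maximally unramified} in \(H\),
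meaning that inertia preserves a positive system in \(\Phi(H)\). This passes
to standard subgroups of \(H\). Let \(j\in\JJ(H_1)\) and \(x=x_j\). The
reductive quotient \(\mathsf S\) of \(S\) is then a maximal torus in the
reductive quotient \(\mathsf H\) of \(H_1\) at \(x\), and
\(jS(F)\cap H_{1,x,0}=jS(F)_0\) \cite[\S\S3.1, 3.4]{Kal19}. Inspection of the
tame affine root systems shows that \(p\) is good for \(\mathsf H\). We use
Lemma \ref{lem:L}(4) to regard the Green function
\(Q^{\mathsf H}_{\mathsf S}\) of \cite{DL} as a function on the Lie algebra,
vanishing off the nilpotent cone.

Put \(\mathsf s=\fs_0/\fs_{0+}\). For \(X\in\mathsf s\), let
\(M_X\subseteq H\) be the standard subgroup whose roots satisfy
\(d\alpha(X)=0\) in \(\bar\ff\). By Remark \ref{rem:p} and tame descent, it is
a twisted Levi subgroup, and \(X\) lifts to an element \(\dot X\in\fs_0\) that
is central in \(\fm_X\). The reductive quotient \(\mathsf M_X\) is the
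connected centraliser of \(X\) in \(\mathsf H\).

\begin{defn}
The Deligne--Lusztig induction of a function \(a\) on \(\mathsf s\) is
\[
Y\mapsto\sum_{X\in\mathsf s}\frac{a(X)}{|\mathsf M_X(\ff)|}
\sum_{g\in\mathsf H(\ff)}Q^{\mathsf M_X}_{\mathsf S}(\Ad(g)^{-1}Y-X).
\]
Let \(R^H_j(a)\) be its inflation to \(\fh_{1,x,0}\), extended by zero and
divided by \(\vol H_{1,x,0}\). Write \(\delta_X\) for the characteristic
function of \(\{X\}\).
\end{defn}

In good characteristic, Deligne--Lusztig induction from a maximal torus
commutes with the unitary Fourier transforms, up to the sign
\((-1)^{\rk\mathsf H-\rk\mathsf S}\). This is the toral case of Letellier's
commutation formula \cite[\S6.2]{Let}, which builds on work of Springer,
Kazhdan, and Lusztig. In our notation, it reads
\begin{equation}\label{eq:let}
R^H_j(a)^\wedge=(-1)^{\rk H^*-\rk S}\,e(H_1)\,R^H_j(\hat a).
\end{equation}

\begin{lem}\label{lem:green}
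The measure \(R^H_j(\delta_X)\) is the average under \(H_{1,x,0}\) of the
translate by \(\dot X\) of \(\iota R^{M_X}_j(\delta_0)\).
\end{lem}

\begin{proof}
By definition, it is the average of
\[
|\mathsf M_X(\ff)|^{-1}\sum_YQ^{\mathsf M_X}_{\mathsf S}(Y)\,
[\dot X+\dot Y+\fh_{1,x,0+}],
\]
where \(\dot Y\) lifts the nilpotent element \(Y\) of \(\Lie\mathsf M_X\). On
each graded piece of \(\fm_X^\perp\), the operators \(\ad\dot X\) and
\(\ad\dot Y\) commute, the first is invertible, and the second is nilpotent.
So Lemma \ref{lem:hensel}(2) applies.
\end{proof}

\subsection{Fourier transforms}

Call a test function on \(\fh_1\) \emph{balanced} if it is supported on
elliptic, regular elements, and its integral over an \(H_{1,\scn}(F)\)-orbit
depends only on the image of the orbit in \(\fc\). Lemma \ref{lem:test}
supplies auxiliary functions for the global argument in Theorem
\ref{thm:fourier}. Neither statement is affected if we change \(\psi\), or
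replace \(B\) by another non-degenerate, invariant, symmetric form. Indeed, up
to a constant, this composes all Fourier transforms with a single equivariant
linear automorphism of \(\fh\).

\begin{lem}\label{lem:test}
Suppose that \(H\) is split and \(q>|\Phi||W|^2\). There are balanced
functions \(h_1\), one for each inner form \(H_1\), such that
\begin{enumerate}
\item the function \(c\mapsto\SO_c(h_1)\) is non-zero and independent of
\(H_1\); and
\item for \(c\) in some non-empty, open set of regular points,
\(e(H_1)\SO_c(\hat h_1)\) is non-zero and independent of \(H_1\).
\end{enumerate}
\end{lem}

\begin{proof}
The statement does not involve \(S\), so we may take \(S\) to be an unramified
Coxeter torus. For a function \(a\) on \(\mathsf s\), put
\(h^a=\sum_jR^H_j(a)\), where \(j\) runs over representatives for the
\(H_{1,\scn}(F)\)-orbits in \(\JJ(H_1)\).

Let \(U\) be the set of elements whose discriminant is a unit. If
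\(M_X\ne S\), then Lemma \ref{lem:green} shows that \(R^H_j(\delta_X)\)
vanishes on \(U\). If \(M_X=S\), then it is the average of
\(|\mathsf S(\ff)|^{-1}j_*[\dot X+\fs_{0+}]\). The average may be taken over
the parahoric subgroup of \(H_{1,\scn}(F)\), since the image of that group and
\(jS(F)_0\) generate \(H_{1,x,0}\). For regular \(Z\in\fs\), the map
\(j\mapsto j(Z)\) identifies \(\JJ(H_1)\) with the rational points of
\(\chi^{-1}(\chi(Z))\). So the integral of \(h^a\) over any
\(H_{1,\scn}(F)\)-orbit in \(U\) with image \(c\) is
\[
\vol(S(F)_0)^{-1}\sum_{Z\in\fs_0,\ \chi(Z)=c}a(Z).
\]
When the sum is non-empty, there are \(|H^1(F,S_\scn)|\) such orbits.

Put \(\ell=\dim S\). At most \(|\Phi|q^{\ell-1}\) elements \(X\in\mathsf s\)
have \(M_X\ne S\). Choose \(X\) with \(M_X=S\), and put
\(h_1=h^{\delta_X}\). This function is balanced and satisfies (1). By
\eqref{eq:let}, to prove (2) we need \(Z\in\mathsf s\) with \(M_Z=S\) and
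\(\sum_w\psi(B(wX,Z))\ne0\), where \(w\) runs over the \(\Gamma\)-fixed
elements of the Weyl group of \(H\). The squared absolute values of these
sums, taken over all \(Z\), add up to at least \(q^\ell\). The \(Z\) with
\(M_Z\ne S\) contribute at most \(|\Phi||W|^2q^{\ell-1}\), so such a \(Z\)
exists.
\end{proof}

\begin{thm}\label{thm:fourier}
If \((h_i)\) is a null tuple on inner forms \(\fh_i\), then
\((e(H_i)\hat h_i)\) is null.
\end{thm}

\begin{proof}
In characteristic \(0\), Waldspurger's theorem says the following
(\cite[\S1]{Wal}; see also \cite[\S2.7]{KV06} and
\cite[Theorem 4.1.3]{KV12}). Each \(h_i\) has a transfer to the quasi-split
form, that is, a function with the same stable orbital integrals. Moreover,
the Fourier transform of any transfer of \(h_i\) is a transfer of
\(e(H_i)\hat h_i\). The sum of the transfers of the \(h_i\) is a transfer of
\(0\), and the assertion follows.

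Suppose that \(F\) has characteristic \(p\). By Krasner's lemma, there are a
global function field \(k\), a place \(v\) with \(k_v=F\), and a finite Galois
extension \(k'/k\) such that \(k'\otimes_kF\) is a field that splits \(H^*\).
So \(H^*\) is the localisation of a quasi-split \(k\)-group \(\dot H\) that
splits over \(k'\). Choose a non-degenerate, invariant, symmetric form on
\(\dot\fh\), and a non-trivial character of \(\mathbb A/k\), where
\(\mathbb A\) is the ring of ad\`eles. Choose two further places \(v_1\) and
\(v_2\) that split in \(k'\) and at which Lemma \ref{lem:test} applies.

We use two consequences of Tate--Nakayama and Poitou--Tate duality
\cite[Chapter I]{Mil}, for a \(k\)-torus \(T\) that is anisotropic at some
place \(w_0\). First, the sequence
\begin{equation}\label{eq:TN}
H^1(k,T)\to\bigoplus_wH^1(k_w,T)\to X_*(T)_{\Gal(k^{\mathrm{sep}}/k)}
\end{equation}
is exact, its first map has finite kernel, and the summand at \(w_0\) surjects
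onto the finite group on the right. Second, a locally trivial class in
\(H^2(k,T)\) is trivial, since \(H^1(k,X^*(T))\) injects into
\(H^1(k_{w_0},X^*(T))\).

Take for \(T\) a maximal torus of the adjoint group of \(\dot H\) that is
elliptic at \(v\) and \(v_1\). By Remark \ref{rem:homog}, the class of \(H_i\)
comes from \(H^1(F,T)\). By \eqref{eq:TN}, there is an inner form
\(\dot H_i\) of \(\dot H\) that localises to \(H_i\) at \(v\), and is trivial
away from \(v\) and \(v_1\). At those other places, identify \(\dot H_i\) with
\(\dot H\), compatibly with integral structures almost everywhere. By the
product formula \cite{Kot}, the Kottwitz sign of \(\dot H_i\) at \(v_1\) is
\(e(H_i)\).

For a factorisable test function \(f\) on \(\dot\fh_i(\mathbb A)\) that has a
balanced component, say at \(w_0\), put
\[
I_i(f)=\int_{\dot H_{i,\scn}(k)\backslash\dot H_{i,\scn}(\mathbb A)}
\sum_{Y\in\dot\fh_i(k)}f(\Ad(g)^{-1}Y)\,dg.
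\]
We use Haar measures that correspond under the inner twists. Only finitely
many \(c\in\fc(k)\) contribute. Each is regular, and the corresponding torus
\(T_c\subseteq\dot H_{i,\scn}\) is independent of \(i\) and anisotropic at
\(w_0\). If \(\chi^{-1}(c)\) has an ad\`elic point, then it has a rational
point, by Remark \ref{rem:homog}. The map from its rational orbits to its
ad\`elic orbits is then the first map in \eqref{eq:TN}. Since \(f_{w_0}\) is
balanced, the integral of \(f\) over an ad\`elic orbit is unchanged by the
action of \(H^1(k_{w_0},T_c)\). So the orbits in each fibre of the second map
in \eqref{eq:TN} make the same total contribution. Unfolding gives
\begin{equation}\label{eq:trace}
I_i(f)=\sum_ca_c\SO_c(f),
\end{equation}
where \(a_c>0\) depends only on \(T_c\) and its Haar measure, and \(\SO_c(f)\)
is the integral of \(f\) over the ad\`elic points of \(\chi^{-1}(c)\). Up to
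positive normalising factors that are independent of \(i\), this integral is
the product of the local stable orbital integrals.

Fix a regular \(c_0\in\fc(F)\). We must show that
\(\sum_ie(H_i)\SO_{c_0}(\hat h_i)=0\), and may assume that \(c_0\) comes from
\(\fh_1\). By weak approximation, choose \(Y\in\dot\fh_1(k)\) whose image
\(\dot c\) has three properties. At \(v\), it is close enough to \(c_0\) to
give the same sum. At \(v_1\), it lies in the open set of Lemma
\ref{lem:test}(2). At \(v_2\), the function of Lemma \ref{lem:test}(1) does
not vanish on it.

Define \(f_i\) on \(\dot\fh_i(\mathbb A)\) as follows. Its component at \(v\)
is \(h_i\), and its component at \(v_1\) is the function of Lemma
\ref{lem:test}. The other components are independent of \(i\), and we specify
their Fourier transforms. At \(v_2\), take the function of Lemma
\ref{lem:test}, cut off to the preimage of a small, compact, open
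neighbourhood of \(\dot c\). Elsewhere, take the characteristic function of a
lattice containing \(Y\), the standard one at almost all places. If the
neighbourhood is small enough, then \(\dot c\) is the only point that
contributes to any \(I_i(\hat f_i)\).

Both \(f_i\) and \(\hat f_i\) have a balanced component, and Poisson summation
gives \(I_i(f_i)=I_i(\hat f_i)\). Sum over \(i\), and apply \eqref{eq:trace}.
On the left, the factors away from \(v\) are independent of \(i\), so we get
\(0\). On the right, we get a non-zero multiple of
\(\sum_ie(H_i)\SO_{\dot c}(\hat h_i)\).
\end{proof}

Since the Fourier transform commutes with averaging, we obtain the following.

\begin{cor}\label{cor:fourier}
If \((m_j)\) is a smooth, good system on \(\fh\), then so is
\((e(H_1)\hat m_j)\).
\end{cor}

\section{Character formul\ae}\label{sec:char}

\subsection{Notation}

Let \(\theta\) be a smooth character of \(S(F)\). By
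\cite[Proposition 3.6.7]{Kal19}, it has a Howe factorisation. This consists of
twisted Levi subgroups \(S\subseteq G^0\subseteq\dotsb\subseteq G^d=G\),
numbers \(0<r_0<\dotsb<r_{d-1}\), characters \(\phi_i\) of \(G^i(F)\), and a
depth-zero character \(\phi_{-1}\) of \(S(F)\), such that
\(\theta=\prod_{i=-1}^d\phi_i|_{S(F)}\). For \(0\le i<d\), the character
\(\phi_i\) is generic of depth \(r_i\). Thus there is a central element
\(X_i\in\fg^i\) of depth \(-r_i\) such that
\begin{equation}\label{eq:generic}
\phi_i(g)=\psi(B(X_i,L(g)))\quad\text{and}\quad\ord d\alpha(X_i)=-r_i
\end{equation}
for all \(g\in G^i_{x,r_i}\) and
\(\alpha\in\Phi(G^{i+1})\setminus\Phi(G^i)\), where \(x\) is the point
determined by \(S\). Since \(p\nmid|\pi_1(G^i_\der)|\), we may arrange, after
changing \(\phi_{-1}\), that \(\phi_i\) comes from a character of
\((G^i/G^i_\der)(F)\) \cite[\S3.5]{Kal19}. It then makes sense, and satisfies
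\eqref{eq:generic}, on every inner form of \(G^i\).

\begin{defn}
We call \((S,\theta)\) a \emph{tame elliptic pair} if \(S\) is maximally
unramified in \(G^0\).
\end{defn}

We assume this from now on. The regular pairs of \cite{Kal19} and the
non-singular pairs of \cite{KalSLP} are tame elliptic pairs that satisfy a
further condition in depth zero.

Let \(H\) be a standard subgroup, and put \(H^i=H\cap G^i\). Given
\(j\in\JJ(H_1)\), put \(x=x_j\), and abbreviate \(jS\) and \(H^i_j\) to \(S\)
and \(H^i\). Write \(\mathsf H^0\) for the reductive quotient of \(H^0\) at
\(x\). Following \cite{Yu}, put
\begin{gather*}
K^0=S(F)H^0_{x,0},\qquad J^{i+1}=(H^i,H^{i+1})_{x,(r_i,r_i/2)},\qquad
K^{i+1}=K^iJ^{i+1},\\
K_H=K^d,\qquad N_H=H^0_{x,0+}J^1\dotsm J^d.
\end{gather*}
The group \(N_H\) is pro-\(p\), and \(K_H/N_H=K^0/H^0_{x,0+}\). Every element
of \(K_H\), or of \(K_H/N_H\), is uniquely a commuting product of an element
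of order prime to \(p\) modulo \(\Lambda\) and a topologically unipotent
element.

The quotient \(V_i\) of \(J^{i+1}\) by \((H^i,H^{i+1})_{x,(r_i,(r_i/2)+)}\) is
a symplectic \(\mathbb F_p\)-space, possibly zero. Yu maps \(J^{i+1}\) onto
the Heisenberg group \(V_i\times\mu_p\), by a homomorphism that restricts to
\(\phi_i\) on \(H^i_{x,r_i}\). This gives a Heisenberg--Weil representation
\(\omega_i\) of \(K^i\ltimes J^{i+1}\). We use the following facts.
\begin{itemize}
\item[(W1)] Let \(T\subseteq H^i\) be a tame maximal torus whose building
contains \(x\). Yu's homomorphism is the restriction of its analogue over a
tame splitting field of \(T\), and that analogue sends the root subgroups
outside \(H^i\) to elements with trivial \(\mu_p\)-component
(\cite[\S11]{Yu}, \cite[\S3.3]{HM}).
\item[(W2)] If \(V'\) is an isotropic subspace, and \(U\) is a \(p\)-group of
symplectic transformations preserving it, then the Heisenberg--Weil
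representation of \(U\ltimes(V_i\times\mu_p)\) is induced from the
representation of \(U\ltimes(V'^\perp\times\mu_p)\) attached to
\(V'^\perp/V'\) \cite[Theorem 2.4]{Ger}.
\item[(W3)] The Heisenberg--Weil representation of an orthogonal sum is the
tensor product of those of the summands \cite[Corollary 2.5]{Ger}. If a
symplectic transformation \(g\) of a \(2n\)-dimensional space fixes no
non-zero vector, then its trace in the Weil representation is the Legendre
symbol of \((-1)^n\det(g-1)\) \cite{Tho}.
\end{itemize}

\begin{defn}
Define class functions \(w_i\) on \(K^i\) by \(w_0=\phi_0\) and
\[
w_{i+1}(kz)=\phi_{i+1}(kz)\,w_i(k)\tr\omega_i(k\ltimes z)
\qquad(k\in K^i,\ z\in J^{i+1}).
\]
Put \(w_H=w_d\). Let \(\nu^i_j\) be the function on \(H^i(F)\) that is
supported on the topologically unipotent elements \(u\) of \(K^i\), and is
given there by
\[
\nu^i_j(u)=(-1)^{\rk H^0-\rk S}\,
Q^{\mathsf H^0}_{\mathsf S}(\bar u)\,w_i(u)/\vol(K^i/\Lambda).
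\]
This is a smooth system on \(H^i\). Put \(\nu^H_j=\nu^d_j\).
\end{defn}

Now take \(H=G\). The Deligne--Lusztig character of \(K_G/N_G\) attached to
\(\phi_{-1}\) is given, on an element with Jordan decomposition \(tu\), by
\begin{equation}\label{eq:DL}
\mathcal R(tu)=|\mathsf C(\ff)|^{-1}
\sum_{\substack{g\in\mathsf G^0(\ff)\\ g^{-1}tg\in S_{p'}}}
\phi_{-1}(g^{-1}tg)\,Q^{\mathsf C}_{g\mathsf Sg^{-1}}(u),
\end{equation}
where \(\mathsf C\) is the connected centraliser of \(t\) in \(\mathsf G^0\)
(\cite[Theorem 4.2]{DL}; see \cite[\S2]{DM} and \cite[\S2]{KalSLP} for
disconnected groups). Let \(\epsilon=\prod_i\epsilon_x^{G^{i+1}/G^i}\) be the
sign character of \(K_G/N_G\) provided by \cite[Theorem 3.4]{FKS}.

\begin{defn}\label{defn:theta}
For \(j\in\JJ(G_1)\), extend the function
\(f_j=(-1)^{\rk G^0-\rk S}\epsilon\,\mathcal R\,w_G\) by zero from \(K_G\) to
\(G_1(F)\). Put \(m_j=f_j/\vol(K_G/\Lambda)\) and
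\[
\Theta_j=\int_{G_1(F)/\Lambda}\overline m_{gj}\,dg
=\vol(S(F)/\Lambda)\int_{G_1(F)\cdot j}\overline m_{j'}\,dj'.
\]
\end{defn}

\begin{rem}\label{rem:packet}
If \(\theta\) is non-singular, then \(f_j\) is the character of a
representation \(\sigma_j\) of \(K_G\). Its compact induction is the
finite-length, supercuspidal representation \(\pi_j\) produced by the twisted
Yu construction \cite[\S\S4.1, 4.3]{FKS}. By the Frobenius formula,
\(\Theta_j\) is the character of \(\pi_j\). The L-packets of
\cite{Kal19,KalSLP} are the sets of constituents of the \(\pi_j\), and their
proposed stable characters are the sums in Theorem \ref{thm:stable}
\cite[\S4.4]{FKS}. The case treated in \cite{DS} is that of unramified \(S\),
with \(d=1\) and \(G^0=S\). For singular \(\theta\), the convergence of
\(\Theta_j\) is part of Theorem \ref{thm:stable}.
\end{rem}

\subsection{Roots of unity}

\begin{defn}
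Let \(s\in S_{p'}\) and \(j\in\JJ(G_1)\), and put \(H=H_s=C_G(s)^\circ\). The
space \(V_i\) attached to \(G\) is the orthogonal sum of \(V_i^s\) and
\((s-1)V_i\). Let \(c_i(s)\in\{\pm1\}\) be the trace of \(s\) in the Weil
representation of the second summand. Put
\[
\eta(s)=e(G_1)\,e(H_j)\,(-1)^{\rk G^0_j-\rk H^0_j}\,\epsilon(s)
\prod_{i=0}^{d-1}c_i(s).
\]
\end{defn}

\begin{prop}\label{prop:sign}
The sign \(\eta(s)\) is independent of \(G_1\) and \(j\).
\end{prop}

\begin{proof}
Write \(\doteq\) for equality up to a factor that is independent of \(G_1\)
and \(j\). We use the terminology of \cite{DS}. A root \(\alpha\) has field of
definition \(F_\alpha\), with residue field \(\ff_\alpha\) and ramification
degree \(e_\alpha\). It is symmetric if \(-\alpha\in\Gamma\alpha\). In that
case, it is ramified or unramified according to the quadratic extension
\(F_\alpha/F_{\pm\alpha}\), where \(F_{\pm\alpha}\) is the field of definition
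of \(\{\pm\alpha\}\). The jumps of the filtration of the root space at \(x\)
form a coset \(\ord_x\alpha\) of \(e_\alpha^{-1}\Z\).

For symmetric \(\alpha\), choose an \(F_\alpha\)-rational root vector \(Y\),
with conjugate \(Y'\) over \(F_{\pm\alpha}\), and write
\([Y,Y']=bH_\alpha\). The toral invariant \(\zeta_j(\alpha)\in\{\pm1\}\) is
the class of \(b\in F_{\pm\alpha}^\times\) modulo norms from \(F_\alpha\). For
any standard \(M\), we have \cite[\S4]{Kal15}
\begin{equation}\label{eq:toral}
e(M_j)\doteq\prod_{\alpha\in\Gamma\backslash\Phi(M)_{\mathrm{sym}}}
\zeta_j(\alpha).
\end{equation}
We recall the reason, which is valid in any characteristic. The relative
position of \(j\) and \(j'\) is a class in \(H^1(F,S/Z(M))\), represented under
Tate--Nakayama duality by a cocharacter \(\lambda\). Then
\(e(M_j)e(M_{j'})\) is the parity of \(\sum\langle\beta,\lambda\rangle\), with
\(\beta\) running over \(\Phi(M)/\pm\). The product
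\(\zeta_j(\alpha)\zeta_{j'}(\alpha)\) is the image of the class in the
cohomology of the norm-one torus of \(F_\alpha/F_{\pm\alpha}\), which is the
parity of the same sum over \(\Gamma\alpha/\pm\). Asymmetric orbits contribute
nothing, because each orbit of roots sums to \(0\).

By \eqref{eq:toral}, the product of the first three factors of \(\eta(s)\) is
\(\doteq\prod\zeta_j(\alpha)\), over the orbits of symmetric roots
\(\alpha\notin\Phi(G^0)\) with \(\alpha(s)\ne1\). Each \(\alpha(s)\) is a root
of unity of order prime to \(p\), which we identify with its reduction.

By \cite[Definition 3.1 and Theorem 3.4]{FKS}, the value
\(\epsilon_x^{G^{i+1}/G^i}(s)\) is a product
\(\epsilon_\sharp(s)\epsilon_\flat(s)\epsilon_f(s)\). The factor
\(\epsilon_\flat(s)\) is defined in terms of the root data, the Galois action,
and the values \(\alpha(s)\), so it is independent of \(j\). The other two
factors, like \(c_i(s)\), are products over the \(\pm\Gamma\)-orbits of roots
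\(\alpha\in\Phi(G^{i+1})\setminus\Phi(G^i)\) with \(\alpha(s)\ne1\). We
compare them orbit by orbit, writing \(r=r_i\). The traces are those of
\cite[\S4]{Ger}, as computed in \cite[\S4.3]{DS}.

If \(\alpha\) is asymmetric, then it contributes the quadratic character
\(\sgn_{\ff_\alpha^\times}\alpha(s)\) to both \(\epsilon_\sharp(s)\) and
\(c_i(s)\) when \(r/2\in\ord_x\alpha\), and nothing otherwise. These
contributions cancel.

If \(\alpha\) is symmetric and ramified, then \(\alpha(s)=-1\), and the root
does not occur in \(V_i\). It contributes \(\zeta_j(\alpha)\) to
\(\epsilon_f(s)\), which cancels the factor \(\zeta_j(\alpha)\) found above.

Suppose that \(\alpha\) is symmetric and unramified, and let \(\ff_\alpha^1\)
be the norm-one subgroup of \(\ff_\alpha^\times\). When
\(r/2\in\ord_x\alpha\), the root contributes
\(\sgn_{\ff_\alpha^1}\alpha(s)\) to \(\epsilon_\sharp(s)\), and the negative
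of this to \(c_i(s)\). Otherwise it contributes nothing. Since
\(\ord b\in2\ord_x\alpha\), the coset \(\ord_x\alpha\) is \(e_\alpha^{-1}\Z\)
if \(\zeta_j(\alpha)=1\), and \(e_\alpha^{-1}(\Z+\frac12)\) otherwise. Also
\(e_\alpha r\in\Z\), by \eqref{eq:generic}. So the contribution is always
\(-(-1)^{e_\alpha r}\zeta_j(\alpha)\), and its product with
\(\zeta_j(\alpha)\) is independent of \(j\).
\end{proof}

\subsection{Descent to topologically unipotent elements}

\begin{prop}\label{prop:descent}
For \(j\in\JJ(G_1)\), we have
\[
e(G_1)m_j\sim\sum_{s\in S_{p'}}\theta(s)\eta(s)\,
\iota\bigl(s\cdot e(H_{s,j})\nu^{H_s}_j\bigr),
\]
where \(s\cdot{}\) denotes translation. Only finitely many terms meet any
compact set.
\end{prop}

\begin{proof}
The last assertion holds because \(S_{p'}/\Lambda\) is finite. Let \(h\) be a
\(\KK_j\)-invariant test function. For \(\bar k\in K_G/N_G\), let
\(\Psi(\bar k)\) be the mean of \(\epsilon w_Gh\) over the coset \(\bar k\).
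This is a class function. Substituting \eqref{eq:DL}, and writing \(H\) for
\(H_s\), we find that
\begin{align*}
(-1)^{\rk G^0-\rk S}m_j(h)
&=|K_G/\Lambda N_G|^{-1}\sum_{\bar k}\mathcal R(\bar k)\Psi(\bar k)\\
&=\sum_{s\in S_{p'}}\frac{\phi_{-1}(s)}{|K_H/\Lambda N_H|}
\sum_{\bar u}Q^{\mathsf H^0}_{\mathsf S}(\bar u)\Psi(s\bar u),
\end{align*}
where \(\bar u\) runs over the unipotent elements of \(\mathsf H^0(\ff)\). We
have used that \(\mathsf H^0\) is the connected centraliser of \(s\) in
\(\mathsf G^0\), and that
\(|K_H/\Lambda N_H|=[S(F):\Lambda S(F)_0]\,|\mathsf H^0(\ff)|\), and likewise
for \(G\).

Lift \(\bar u\) to \(u\in H^0_{x,0}\). Conjugation by \(s\) has order prime to
\(p\). Taking fixed points on Moy--Prasad quotients therefore shows that the
centraliser of \(s\) in \(N_G\) is \(N_H\). The prime-to-\(p\) part of any
element of \(suN_G\) lies in \(sN_G\), so it is \(N_G\)-conjugate to \(s\).
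Thus conjugation gives a bijection
\(N_G\times^{N_H}suN_H\to suN_G\). The same holds modulo small, open, normal
subgroups, so \(\Psi(s\bar u)\) is the mean of \(\epsilon w_Gh\) over
\(suN_H\).

By (W1), the Heisenberg group attached to \(H\) at step \(i\) is the subgroup
\(V_i^s\times\mu_p\) of that attached to \(G\). A topologically unipotent
element \(k\) of the group \(K^i\) attached to \(H\) acts unipotently on
\((s-1)V_i\), and commutes with \(s\). So \(\det(sk-1)=\det(s-1)\) there. By
(W3) and induction on \(i\), we get
\[
w_G(su')=\prod_{i=0}^d\phi_i(s)\cdot\prod_{i=0}^{d-1}c_i(s)\cdot w_H(u')
\qquad\text{for all }u'\in uN_H.
\]
Finally, \(\epsilon(su')=\epsilon(s)\), since \(p\) is odd. Substituting these
values gives the result.
\end{proof}

\subsection{An inductive formula for Fourier transforms}

\begin{prop}\label{prop:step}
Let \(H\) be standard and \(0\le i<d\). Put \(M=H^i\) and \(r=r_i\), and let
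\(n\) be the dimension of the orthogonal complement \(\fm^\perp\) of \(\fm\)
in \(\fh^{i+1}\). Then, as systems on \(\fh^{i+1}\),
\[
\bigl(L_*(\phi_{i+1}^{-1}\nu^{i+1}_j)\bigr)^\wedge
\sim q^{rn/2}\,\iota\bigl((L_*\nu^i_j)^\wedge\bigr).
\]
Moreover, \(\lvert\det(\ad Z\mid\fm^\perp)\rvert=q^{rn}\) for all \(Z\) in the
support of \((L_*\nu^i_j)^\wedge\).
\end{prop}

\begin{proof}
Write \(J=J^{i+1}\), \(V=V_i\), and \(X=X_i\). Fix a unipotent element
\(\bar u\in\mathsf H^0(\ff)\), and let \(C\) be its preimage in \(K^i\). Let
\(\nu'\) be the restriction of \(\nu^i_j\) to \(C\), and \(\nu\) the
restriction of \(\phi_{i+1}^{-1}\nu^{i+1}_j\) to \(CJ\). It suffices to prove
the assertions for \(\nu\) and \(\nu'\). Directly from the definition of
\(w_i\), we have
\begin{equation}\label{eq:equi}
\nu'(kg)=\nu'(k)\phi_i(g)\qquad\text{for }g\in M_{x,r}.
\end{equation}

The element \(\bar u\) lies in the unipotent radical of a Borel
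\(\ff\)-subgroup. So there are points \(y\) of the building of \(H^0\),
arbitrarily close to \(x\), for which \(C\subseteq M_{y,0+}\). Choose \(y\) so
close that, for \(t\in\{0,r/2,r\}\), the filtration steps of depths \(t\) and
\(t+\) at \(y\) lie between those of depths \(t+\) and \(t\) at \(x\), also
over a tame splitting field.

Identify \(V\) with \(\fm^\perp_{x,r/2}/\fm^\perp_{x,(r/2)+}\), where the
pairing is \(\psi(B(X,[\cdot,\cdot]))\). The image \(V'\) of
\(\fm^\perp_{y,(r/2)+}\) is isotropic, and \(V'^\perp\) is the image of
\(\fm^\perp_{y,r/2}\). The elements of \(C\) preserve \(V'\), and act
trivially on
\[
V_y=V'^\perp/V'=\fm^\perp_{y,r/2}/\fm^\perp_{y,(r/2)+}.
\]
Put \(J^\circ=(M,H^{i+1})_{y,(r+,(r/2)+)}\). The preimage of \(V'\) in \(J\)
is \(J'=M_{x,r}J^\circ\). Apply (W1) to a torus whose building contains \(x\)
and \(y\). It shows that \(J^\circ\) maps into the subgroup \(V'\times\{1\}\).
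So the \(\mu_p\)-component defines a character \(\tilde\phi\) of \(J'\) that
equals \(\phi_i\) on \(M_{x,r}\) and is trivial on \(J^\circ\).

The Heisenberg representation attached to \(V_y\) has character
\(|V_y|^{1/2}\tilde\phi\) on \(J'\), and \(0\) elsewhere. Let \(k\in C\), and
let \(dz\) be the Haar probability measure on \(J\). By (W2) and the formula
for an induced character, the measure \(\tr\omega_i(k\ltimes z)\,dz\) on
\(k\ltimes J\) is the average under conjugation by \(J\) of
\[
[V:V'^\perp]\,|V_y|^{1/2}\,\tilde\phi(z)1_{J'}(z)\,dz
=|V_y|^{-1/2}\tilde\phi\cdot[J'].
\]
Integrate against \(\nu'\), push forward along the multiplication map
\(K^i\ltimes J\to K^{i+1}\), and use \eqref{eq:equi}. This gives
\[
\nu\sim|V_y|^{-1/2}\,\nu'*[J^\circ].
\]

Put \(\mu=L_*\nu'\). It is supported on \(\fm_{y,0+}\). By \eqref{eq:equi},
\eqref{eq:generic}, and Lemma \ref{lem:L}(1), it transforms under translation
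by \(\fm_{y,r}\) through the character \(\psi(B(X,\cdot))\). So \(\hat\mu\) is
invariant under translation by \(\fm_{y,0}\), and is supported on
\(-X+\fm_{y,(-r)+}\). For \(Z\) in this set, \eqref{eq:generic} shows that
\(\ad Z\) maps each \(\fm^\perp_{y,t}\) onto \(\fm^\perp_{y,t-r}\), with
determinant of absolute value \(q^{rn}\). This proves the second assertion.

By Lemma \ref{lem:L}(2), we have
\(L_*(\nu'*[J^\circ])=\mu*[\fm^\perp_{y,(r/2)+}]\). The Fourier transform of
this measure is the product of \(\hat\mu\) on \(\fm\) and the characteristic
function of \(\fm^\perp_{y,-r/2}\). Put \(v=\vol\fm^\perp_{y,-r/2}\). Applying
Lemma \ref{lem:hensel}(1) to each coset of \(\fm_{y,0}\) in the support of
\(\hat\mu\), we get
\[
(L_*\nu)^\wedge\sim|V_y|^{-1/2}\,v\,\iota\hat\mu.
\]
Finally, \(v=q^{rn}\vol\fm^\perp_{y,r/2}
=q^{rn}|V_y|\vol\fm^\perp_{y,(r/2)+}\), and the last volume is \(v^{-1}\) by
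duality. So \(|V_y|^{-1/2}v=q^{rn/2}\).
\end{proof}

\section{Stable character sums}\label{sec:stable}

We begin with depth zero. The residue field may be too small for
\(\mathsf s\) to contain a regular element, so we argue by induction, using
only a non-central one.

\begin{lem}\label{lem:zero}
If \(S\) is maximally unramified in the standard subgroup \(H\), then the
system \((R^H_j(\delta_0))\) is good.
\end{lem}

\begin{proof}
We use induction on \(\dim H\). If \(H=S\), then every system is good.
Otherwise, choose an inertia-stable positive system in \(\Phi(H)\). The sum of
the positive coroots is fixed by inertia, so it defines an element of
\(\mathsf s\otimes\bar\ff\), on which each simple root takes the value \(2\).
Hence there is \(X\in\mathsf s\) with \(M_X\ne H\).

By induction, Remark \ref{rem:ops}, and Lemmas \ref{lem:green} and
\ref{lem:lift}(1), the system \((R^H_j(\delta_X))\) is good. By Corollary
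\ref{cor:fourier} and \eqref{eq:let}, so is \((R^H_j(\hat\delta_X))\).
Multiplying it by the characteristic function of \(\fh_{0+}\) gives
\(\hat\delta_X(0)R^H_j(\delta_0)\), and \(\hat\delta_X(0)\ne0\).
\end{proof}

\begin{prop}\label{prop:unip}
For every standard subgroup \(H\), the system \((e(H_1)\nu^H_j)\) is good.
\end{prop}

\begin{proof}
We show by induction on \(i\) that \((e(H^i_j)\nu^i_j)\) is a good system on
\(H^i\), using Remark \ref{rem:ops} freely. The system
\(e(H^0_j)L_*(\phi_0^{-1}\nu^0_j)\) is a constant multiple of
\(R^{H^0}_j(\delta_0)\). So the case \(i=0\) follows from Lemma
\ref{lem:zero}.

Assume the assertion for \(i\). By Corollary \ref{cor:fourier}, the system
\((L_*\nu^i_j)^\wedge\) is good. By Proposition \ref{prop:step} and Lemma
\ref{lem:lift}(1), so is \((L_*(\phi_{i+1}^{-1}\nu^{i+1}_j))^\wedge\). A
second application of Corollary \ref{cor:fourier} shows that
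\(e(H^{i+1}_j)L_*(\phi_{i+1}^{-1}\nu^{i+1}_j)\) is good. Now return to the
group, and multiply by the stable function \(\phi_{i+1}\).
\end{proof}

We state the main theorem with all its hypotheses.

\begin{thm}\label{thm:stable}
Let \(F\) be any non-Archimedean local field, let \(G\) be a connected,
reductive \(F\)-group satisfying Hypothesis \ref{hyp:p}, and let
\((S,\theta)\) be a tame elliptic pair in \(G\).
\begin{enumerate}
\item The integrals in Definition \ref{defn:theta} converge as distributions,
and, as \(G_1\) ranges over the inner forms of \(G\), the sums
\[
S\Theta^{G_1}=e(G_1)\sum_{j\in G_1(F)\backslash\JJ(G_1)}\Theta_j
\]
form a stable family.
\item The stable orbital integrals of \(e(G_1)m_j\) are independent of \(G_1\)
and \(j\).
\item If \(\theta\) is non-singular, and \(\gamma_1\in G_1(F)\) and
\(\gamma_2\in G_2(F)\) are stably conjugate, strongly regular semisimple
elements of two inner forms, possibly equal, then
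\[
e(G_1)\sum_{j\in G_1(F)\backslash\JJ(G_1)}\Theta_{\pi_j}(\gamma_1)
=e(G_2)\sum_{j\in G_2(F)\backslash\JJ(G_2)}\Theta_{\pi_j}(\gamma_2).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Consider the sum in Proposition \ref{prop:descent}. By Proposition
\ref{prop:sign}, its coefficients do not depend on \(G_1\) or \(j\). By
Proposition \ref{prop:unip}, Remark \ref{rem:ops}, and Lemma
\ref{lem:lift}(2), each of its terms is therefore a good system. On the
support of the term indexed by \(s\), every rational character of \(G\) has
the same valuation as at \(s\). So a given test function meets only finitely
many terms, uniformly in \(j\). Since
\[
S\Theta^{G_1}=\vol(S(F)/\Lambda)\int_{\JJ(G_1)}e(G_1)\overline m_j\,dj,
\]
parts (1) and (2) follow from conditions (b) and (a), respectively, of
Definition \ref{defn:good}.

For (3), recall that characters are locally constant on the regular set in any
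characteristic \cite[Theorem B.1.1]{AD04}. Since \(\chi\) is a submersion at
\(\gamma_1\) and \(\gamma_2\), there are non-negative test functions \(h_1\)
and \(h_2\), supported arbitrarily close to these elements, with
\(\chi_*h_1=\chi_*h_2\ne0\). Apply (1) to the null tuple \((h_1,-h_2)\), and
use Remark \ref{rem:packet}.
\end{proof}

\begin{rem}\label{rem:z}
The regular packets of \cite{Kal19} are also defined when \(p\) divides
\(|\pi_1(G_\der)|\), by means of a tame \(z\)-extension \(\tilde G\to G\)
\cite[\S3.7]{Kal19}. If \(G\) satisfies the remaining conditions of Hypothesis
\ref{hyp:p}, then \(\tilde G\) satisfies all of them. The two groups have the
same rational classes of admissible embeddings, and stably conjugate, regular
elements of inner forms of \(G\) have stably conjugate lifts. So Theorem
\ref{thm:stable}(3) holds for these packets too.
\end{rem}

\begin{cor}\label{cor:minimal}
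In the setting of Theorem \ref{thm:stable}, suppose that \(\theta\) is
regular, so that each \(\pi_j\) is irreducible. Let
\(D=\sum_\pi a_\pi\Theta_\pi\) be a finite linear combination of irreducible
characters of \(G_1(F)\). If \(D\) is stable, then \(a_{\pi_j}\) is
independent of \(j\in\JJ(G_1)\). In particular, no proper subset of the packet
supports a non-zero stable character.
\end{cor}

\begin{proof}
Translation by \(\Lambda\) preserves stability. So we may discard from \(D\)
those \(\pi\) on which \(\Lambda\) does not act by \(\theta\). The valuations
of the rational characters of \(G\) define a homomorphism from \(G_1(F)\) to a
lattice, in which \(\Lambda\) embeds with finite index. Let \(b\) be the
characteristic function of the preimage of a set of coset representatives, and
put \(h_j(g)=b(g)m_j(g^{-1})\). Then
\[
\Theta_\pi(h_j)=\dim\Hom_{K_G}(\sigma_j,\pi)=\dim\Hom_{G_1(F)}(\pi_j,\pi),
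\]
so \(D(h_j)=a_{\pi_j}\). By Theorem \ref{thm:stable}(2), all stable orbital
integrals of \(h_j-h_{j'}\) vanish, and hence \(D(h_j)=D(h_{j'})\).
\end{proof}

\end{document}
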